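\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\H}{{\mathbb H}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\BE}{\mathrm{BE}}
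\newcommand{\msup}{\mathrm{sup}}
\newcommand{\msum}{\mathrm{sum}}

\begin{document}

\title[Additive Chow groups]{Additive Chow groups with the modulus condition of Bloch and Esnault}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In \cite{BE}, Theorem 6.4, Bloch and Esnault compute the Chow group of $0$-cycles on $(\A^1,2\{0\})\times(\P^1-\{1\},\{0,\infty\})^{n-1}$ over a field $k$ containing $1/6$. They find
\begin{equation}\label{1.1}
TH^n_M(k,n)\cong\Omega^{n-1}_k ,
\end{equation}
the group of absolute K\"ahler forms. This is the diagonal of a bigraded theory $TH^i_M(k,q)$, proposed in op.\ cit.\ \S 4 as motivic cohomology for the dual numbers. Their modulus condition asks that, along each divisor over the origin $t=0$ of $\A^1$, one of the cube coordinates be congruent to $1$ modulo $t^2$ times an equation for the faces. Later work mostly uses weaker conditions. Ignoring the faces gives the \emph{sup} condition of \cite{P1}, \cite{KL}. Adding up the contributions of all the coordinates gives the \emph{sum} condition of \cite{R}, \cite{BS}.

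We return to the original condition, with an arbitrary modulus $m\{0\}$, $m\ge2$, and write $TH^i_M(k,q;m)$ for the resulting groups. Our aim is to extend \eqref{1.1} to all fields and, in characteristic $0$, to all bidegrees.

In \S 3 we prove that for every field $k$ and all $m$ and $n$
\begin{equation}\label{1.2}
TH^n_M(k,n;m)\cong K^M_n\big(k[t]/(t^m),(t)\big)
\end{equation}
(theorem \ref{thm:milnor}). This is the analog for truncated polynomials of the theorem of Nesterenko--Suslin \cite{NS} and Totaro \cite{T}. It shows that \eqref{1.1} fails for imperfect fields of characteristic $2$. For the sum condition, R\"ulling \cite{R} found the de Rham--Witt groups $\mathbb W_{m-1}\Omega^{n-1}_k$, which agree with the right side of \eqref{1.2} as pro-groups in $m$ (\cite{RS}, \cite{GK}). An isomorphism for each fixed $m$ is announced in \cite{P3}. Note, however, that when $m$ is not invertible the symbol map need not be defined on the groups with the weaker conditions (example \ref{ex:two}). The contribution of the faces is needed for \eqref{1.2}.

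In \S 4 we compare the conditions for cycles of any dimension. If $1/m\in k$, then for every equidimensional $k$-scheme $X$
\begin{equation}\label{1.3}
TH^i_M(X,q;m)\cong TH^i_M(X,q;m)_{\msup}\cong TH^i_M(X,q;m)_{\msum}
\end{equation}
(theorem \ref{thm:compare}). The second isomorphism was conjectured by Krishna and Park for smooth projective $X$ (\cite{KP}, \S 2). The other half of their conjecture, concerning a ``strong sup'' condition, is false (remark \ref{rem:ssup}). The main tool is a correspondence which acts on one cube coordinate and rescales $t$ at the same time. It moves the poles of $1/t$ to a general fibre.

In \S 5 we show that for $k$ of characteristic $0$
\begin{equation}\label{1.4}
TH^i_M(k,q;m)\cong\begin{cases}(\Omega^{q-1}_k)^{\oplus(m-1)}& i=q\\ 0& i\ne q\end{cases}
\end{equation}
(theorem \ref{thm:all}). In particular the cycle group $TH^1_M(k,2)$ is zero, while the $K$-theoretic group of the same name in \cite{BE}, \S 2, is $k$. The reader should be warned that \eqref{1.3} and \eqref{1.4} conflict with \cite{P1}, Theorem 3.1, as stated there, and with the non-vanishing deduced from it in \cite{P2}. Remark \ref{rem:park} gives an explicit admissible surface on whose boundary the regulator of \cite{P1} is not zero, and locates the difficulty.

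The last section deduces the conjecture in \cite{BE}, \S 4: in characteristic $0$ there are additive polylogarithm cycles of every weight, with
\begin{equation}\label{1.5}
\partial\langle a\rangle_n=\langle a\rangle_{n-1}\cdot\{1-a\}_1+\langle 1-a\rangle_1\cdot\{a\}_{n-1}.
\end{equation}
For cycles in weight $2$, compare \cite{P2}.

Two questions are not settled here. In characteristic $p$ we do not compute the groups \eqref{1.3} off the diagonal. When $p$ divides $m$, we do not decide whether the sup and sum conditions agree.

\section{Modulus conditions}

Let $k$ be a field, let $m\ge2$, and let $X$ be an equidimensional separated $k$-scheme of finite type. We write $t$ for the coordinate on $\A^1$ and $y$ for the coordinate on $\square=\P^1-\{1\}$. The function
\[ z=1/(1-y) \]
identifies $\square$ with the affine line, and the faces $y=\infty,0$ with $z=0,1$. Intersection with $z_i=\epsilon$ is denoted $\partial_i^\epsilon$, and $\partial=\sum(-1)^i(\partial^1_i-\partial^0_i)$. For $c\in k^\times$, let $[c]$ be direct image under $t\mapsto ct$.

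Let $Z\subset X\times\A^1\times\square^n$ be integral and closed, contained neither in $\{t=0\}$ nor in a proper face. By a \emph{place} of $Z$ we mean a prime divisor over $t=0$ on the normalization of the closure of $Z$ in $X\times\A^1\times(\P^1)^n$. For a place, or any other valuation $v$, put
\[ a_i=\max(0,-v(z_i))=\max(0,v(1-y_i)),\qquad b=\sum_i|v(y_i)|. \]
Thus $b$ is the multiplicity of the divisor of faces. We consider four conditions on a place, each of which implies the next:
\[
\begin{array}{ll}
(\gen)& b=0,\text{ exactly one $a_i$ is non-zero, and } mv(t)\le a_i;\\
(\BE)& mv(t)+b\le\max_i a_i;\\
(\msup)& mv(t)\le\max_i a_i;\\
(\msum)& mv(t)\le\sum_i a_i .
\end{array}
\]
A place satisfying $(\gen)$ is called \emph{generic}. None of the conditions is affected by a separable algebraic extension of $k$.

\begin{defn}
Let $P$ be one of these conditions. The group $\sZ^q_P(X,n)$ is freely generated by the integral $Z$ of codimension $q$ which meet all faces properly and have the following property. No component of a face of $Z$, including $Z$ itself, lies in $\{t=0\}$, and all places of these components satisfy $P$. Dividing by degenerate cycles gives a complex, and
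\[ TH^i_M(X,q;m)_P:=H_{2q-i-1}\big(\sZ^q_P(X,\bullet)\big). \]
We omit $P$ when $P=\BE$.
\end{defn}

Condition $(\BE)$ is that of \cite{BE}, Definition 4.1, with multiplicities taken on the normalization as in op.\ cit.\ \S 6. So $TH^n_M(k,n;2)$ is the group in \eqref{1.1}.

\begin{lem}\label{lem:val}
Assume the places of $Z$ satisfy $(\msum)$.

(i) For any point of $Z$ with values in a field $L$, and any valuation $v$ of $L/k$ with a center on $X$, one has $mv(t)\le\sum a_i$. In particular $t$ is a unit on $Z$.

(ii) Let $\widehat Z$ be the normalization in $k(Z)$ of the closure of the image of $Z$ in $X\times(\P^1)^n$. Then $\widehat Z$ is birational to $Z$, and the places of $Z$ are the prime divisors of $\widehat Z$ along which $t$ vanishes.
\end{lem}
\begin{proof}
In (i) we may assume $v(t)>0$. After extending $L$, the valuation has a center on the normalized closure of $Z$, and there the Cartier divisor $\sum\{y_i=1\}-m\{t=0\}$ is effective.

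By (i), $t$ is algebraic over the function field of the image of $Z$. So the normalized closure of $Z$ maps birationally to $\widehat Z$. The map is finite on $\{t=0\}$, and it is an isomorphism over the open set where $t$ is regular. This gives (ii).
\end{proof}

Let $\mu_i:\square^{n+1}\to\square^n$ be the flat map which replaces $(z_i,z_{i+1})$ by $z_iz_{i+1}$.

\begin{lem}\label{lem:mu}
$\mu_i^*$ maps $\sZ^q_P(X,n)$ to $\sZ^q_P(X,n+1)$.
\end{lem}
\begin{proof}
Each face of $\mu_i^*Z$ has the form $Y$, $\square\times Y$ or $\mu^*Y$ for a face $Y$ of $Z$. So it is enough to examine a place $v$ of $\mu_i^{-1}Z$ for $Z$ integral. Note that $\mu_i^{-1}Z$ satisfies the inequality of lemma \ref{lem:val}(i).

Let $G\subset(\P^1)^3$ be the closure of $\{w=zz'\}$. It is flat over $\P^1_w$. The normalization of $\widehat Z\times_{\P^1}G$ is proper and birational over $\widehat{\mu_i^{-1}Z}$, so $v$ is a divisor on it. By flatness $v$ lies over a place $V$ of $Z$, and it is given by a component of the generic fibre over $V$. If $v(w)=0$, both $z$ and $z'$ are non-constant on this component. Otherwise one of them is non-constant and the other has valuation $v(w)$. In either case the list of non-zero $a_j$ is that of $V$, and $b$ has not increased.
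\end{proof}

In the next lemma $\sB\subset\sA$ are two of our cubical groups, possibly with different moduli or with $\Q$-coefficients, and $\sB=0$ is allowed. Let $e$ be a linear combination of the operators $[c]$.

\begin{lem}\label{lem:homotopy}
(i) Every class in $H_n(\sA/\sB)$ is represented by a $Z\in\sA(n)$ with all $\partial^\epsilon_jZ$ in $\sB$.

(ii) For such a $Z$, mark the variable $z_i$ in $Z$ and the variable $z_{i+1}$ in $\mu_i^*Z$. Let $\Gamma$ be an additive operation, defined on these cycles and on their faces in the unmarked variables, which preserves $\sA$ and $\sB$. Assume that $\Gamma$ commutes with faces in the unmarked variables, and that in the marked variable
\begin{equation}\label{2.1}
\partial^\epsilon\Gamma=e\,\partial^\epsilon;\qquad \epsilon=0,1.
\end{equation}
Then the faces of $\Gamma Z$ lie in $\sB$, and $\Gamma Z=eZ$ in $H_n(\sA/\sB)$.
\end{lem}
\begin{proof}
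Part (i) is the normalization theorem of Bloch and Levine, cf.\ \cite{L2}, \S 1. The quotient by degenerate elements is isomorphic to the subcomplex $\bigcap\ker\partial^0_j$. There the $\partial^1_j$ and $\mu_j^*$ satisfy the simplicial identities, and one passes to the Moore complex. For (ii), one has $\partial\,\Gamma\mu_i^*Z\equiv(-1)^i(\Gamma Z-eZ)$ modulo $\sB$.
\end{proof}

\section{Zero-cycles and relative Milnor $K$-groups}

In this section $k$ is arbitrary. For a local ring, $K^M_n$ denotes the improved Milnor $K$-group of \cite{Ke}. It is the usual group if the residue field is infinite, it commutes with filtered colimits, and it has norms for finite \'etale extensions. For a regular local ring containing a field, it is the group of classes over the fraction field which are unramified at all primes of height one (op.\ cit., Proposition 10). Relative groups are defined as kernels.

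Put $\sO=k[t]_{(t)}$. As in \cite{RS}, we start from Milnor's exact sequence for $k(t)$. It says that the tame symbols give an isomorphism
\begin{equation}\label{3.1}
K^M_n(\sO,(t))\cong\bigoplus_{x\in\G_m}K^M_{n-1}(k(x)).
\end{equation}
By \cite{T}, the right side is the quotient of $\sZ^n_\BE(k,n-1)$ by the boundaries of curves on which $t$ is constant. An admissible curve $C\subset\A^1\times\square^n$ on which $t$ is not constant has a symbol
\[ \sigma(C)=N_{k(C)/k(t)}\{y_1,\dots,y_n\}\in K^M_n(k(t)). \]
Since norms commute with tame symbols, the tame symbols of $\sigma(C)$ on $\G_m$ give $\pm\partial C$. Let $V$ be the kernel of the surjection $K^M_n(\sO)\to K^M_n(\sO/t^m)$.

\begin{lem}\label{lem:into}
$\sigma(C)\in V$.
\end{lem}
\begin{proof}
We may pass to $k((t))$, where $\sigma(C)$ becomes a sum of local norms, one for each place $v$ of $C$. Let $\sO_v$ be the complete local ring at $v$. By $(\BE)$, after permuting the coordinates we have $y_1=1+ct^m$ with $c\in\sO_v$. Moreover, either all the $y_i$ are units or $v(c)>0$. Introduce a variable $w$ and consider
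\[ \xi=\{1+cw,y_2,\dots,y_n\}. \]
Put $R=k[[t]][w]_{(t,w)}$. On the regular local ring $\sO_v\otimes_{k[[t]]}R$, the class $\xi$ can ramify only along the prime over $t=0$. There either all its entries are units, or the first entry reduces to $1$. So $\xi$ is unramified, and its norm lies in $K^M_n(R)$.

Norms commute with specialization. Hence the two maps $R\to k[[t]]$ given by $w\mapsto t^m$ and $w\mapsto0$ carry $N\xi$ to the local norm of $\{y_1,\dots,y_n\}$ and to $0$. These two maps agree modulo $t^m$.
\end{proof}

\begin{lem}\label{lem:onto}
If $k$ is infinite or $n=1$, the $\sigma(C)$ generate $V$.
\end{lem}
\begin{proof}
The group $V$ is generated by symbols $\{f,g_2,\dots,g_n\}$ with $f\in1+t^m\sO$ and $g_i\in\sO^\times$ (\cite{KS}, Lemma 1.3.1). By multilinearity and $\{g,g\}=\{-1,g\}$, we may suppose that the non-constant $g_i$ are distinct irreducible polynomials with $g_i(0)=1$. For each of them put
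\[ f_i=\frac{g_i}{g_i+ct^{m+1}}, \]
where $c\in k^\times$ is chosen so that the denominators are prime to all the $g_j$. Write $f=f'\prod f_i^{r_i}$, where $f'$ has neither zero nor pole at the zeros of the $g_j$. Unless its symbol is trivial, the curve $(t,f',g_2,\dots,g_n)$ is admissible. So we are reduced to $f=f_i$.

The relations $\{f_i,-f_i\}=\{f_i,1-f_i\}=0$ give
\[ \{f_i,g_i\}=\{f_i,-c\}+(m+1)\{f_i,t\}. \]
Thus we may replace $g_i$ by $-c$ or by $t$. The resulting curves meet the faces properly. At their only place $v(t)=1$, $a_1=m+1$ and $b\le1$, so they satisfy $(\BE)$.
\end{proof}

\begin{thm}\label{thm:milnor}
For every field $k$ and all $m\ge2$, $n\ge1$, there is an isomorphism
\[ TH^n_M(k,n;m)\cong K^M_n\big(k[t]/(t^m),(t)\big). \]
It sends a rational point $(x,y_1,\dots,y_{n-1})$ to $\{1-t/x,y_1,\dots,y_{n-1}\}$.
\end{thm}
\begin{proof}
By \eqref{3.1} and the two lemmas, only the case $k$ finite and $n\ge2$ remains. We show that both sides are then zero.

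Let $k$ be any algebraic extension of $\F_p$. The right side of \eqref{3.1} is torsion of order prime to $p$. For $p^r\ge m$, the curves $(t,(1-t/x)^{p^r},y_1,\dots,y_{n-1})$ over finite extensions of $k$ show that $p^r$ kills $TH^n_M(k,n;m)$. So this group vanishes. When $k$ is infinite, the relative $K$-group therefore vanishes too. For $k$ finite, apply this to the infinite pro-$\ell$ extensions of $k$ for two primes $\ell$, and take norms.
\end{proof}

\begin{ex}\label{ex:two}
Let $m=2$, let $k$ have characteristic $2$, and let $a\in k-k^2$. Then $t\,dt\wedge da\ne0$ in $\Omega^2_{k[t]/(t^2)}$. The Cathelineau cycle
\[ \Big(\frac1a,a\Big)+\Big(\frac1{1-a},1-a\Big) \]
goes to $0$ in $\Omega^1_k$. Since $d\log(1-at)=a\,dt+t\,da+a^2t\,dt$, the image of its symbol under $d\log$ is $t\,dt\wedge da$. So the map \eqref{1.1} is not injective.

The curve $(t,1+at^2,t)$ satisfies $(\msup)$ but not $(\BE)$. Its symbol also maps to $t\,dt\wedge da$. So the map of theorem \ref{thm:milnor} does not factor through the sup or sum groups.
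\end{ex}

\section{Moving the poles}\label{sec:move}

We return to an arbitrary $X$. Fix an index $i$ and a finite set of integral cycles in $\sZ^q_\msum(X,n)$. For each component $Y$ of a face of one of them in the variables other than $z_i$, let $D_Y\subset\widehat Y$ be the union of the zeros and poles of $t$, the $z_j$ and the $1-z_j$. Let $B_Y$ be the union of the non-regular locus of $\widehat Y$ and the pairwise intersections of the components of $D_Y$. It has codimension $\ge2$.

Call a value $c\ne0,1$ in a separable closure of $k$ \emph{ordinary} if $z_i$ does not contract any $\widehat Y$, or any component of a $D_Y$ or $B_Y$, to the point $c$. All but finitely many values are ordinary. Formulas involving such values are to be read after extension of scalars. We write $Z|_c$ for the intersection of $Z$ with $z_i=c$.

\begin{lem}\label{lem:slice}
Let $c$ be ordinary. Then $Z|_c$ meets the faces properly. At each place of a component of $Y|_c$, the numbers $v(t)$, $(a_j)_{j\ne i}$, $b$ are proportional to those at a place of $Y$ with $a_i=0$.
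\end{lem}
\begin{proof}
The first assertion is clear. By lemma \ref{lem:val}(ii), the place has an extension centered at a point of codimension $1$ in the fibre of $\widehat Y$ over $c$. For reasons of dimension this point is not in $B_Y$. Near it, $t$, the $z_j$ and the $1-z_j$ are units times powers of a local equation of a single component of $D_Y$. That component is the required place.
\end{proof}

Now let $h\in k[x]$ have degree $<m$, and let $s\in k(x)$ have a pole of order $\ge N$ at $x=0$, where $N\ge m$. Assume that the points $c\in\A^1$ with $s(c)\in\{0,1\}$ are separable over $k$, and that for each of them $h(c)$ is $0$, $1$ or ordinary. Let $U\subset\A^1_x$ be the complement of the poles of $s$.

Pull $Z$ back along $z_i=h(x)$ to a cycle $\widetilde Z$ on $X\times\A^1\times U\times\square^{n-1}$. (For constant $h$ this is $U\times Z|_h$.) Define $Z[h,s]$ to be the direct image of $\widetilde Z$ under
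\begin{equation}\label{4.1}
(t,x)\mapsto(tx,\ z_i=s(x)),
\end{equation}
the other coordinates being unchanged.

\begin{lem}\label{lem:op}
The map \eqref{4.1} is finite on $\widetilde Z$, and $Z[h,s]\in\sZ^q_\msum(X,n)$. The construction commutes with faces in the other variables, and
\begin{equation}\label{4.2}
\partial^\epsilon_i\,Z[h,s]=\sum_{c\in\A^1,\ s(c)=\epsilon}[c]\,Z|_{h(c)},
\end{equation}
where the $c$ are counted with multiplicity. Suppose further that $v(t)\le\sum\delta_ja_j$ on $Z$ for all valuations as in lemma \ref{lem:val}, with $0<\delta_j\le1/m$. Then the same holds on $Z[h,s]$ with $\delta_i$ replaced by $1/N$.
\end{lem}
\begin{proof}
Let $v$ be such a valuation at a point of $\widetilde Z$, and put $\alpha=\sum_{j\ne i}\delta_ja_j$. If $v(x)>0$, then $h(x)$ is integral and
\[ v(tx)\le\alpha+v(x)\le\alpha-v(s)/N. \]
If $v(x)\le0$, then $v(h(x))\ge(m-1)v(x)$ and
\begin{equation}\label{4.3}
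v(tx)\le\alpha+v(x)/m .
\end{equation}
This gives the last assertion, and with all $\delta_j=1/m$ it gives $(\msum)$.

Suppose $tx$, $s$ and the other $z_j$ are integral at $v$. Then $v(x)\le0$ and $\alpha=0$, so \eqref{4.3} forces $v(x)=0$. Thus $v$ has a center on $\widetilde Z$. The map is therefore proper on $\widetilde Z$, and being affine it is finite. Proper intersection with the faces follows from lemma \ref{lem:slice}. The formulas for the faces are the projection formula.
\end{proof}

\begin{thm}\label{thm:compare}
Assume $1/m\in k$. For every $X$ and $q$, the inclusions
\[ \sZ^q_\gen(X,\bullet)\subset\sZ^q_\BE(X,\bullet)\subset\sZ^q_\msup(X,\bullet)\subset\sZ^q_\msum(X,\bullet) \]
induce isomorphisms on homology.
\end{thm}
\begin{proof}
We show that $\sZ_P/\sZ_\gen$ is acyclic for each $P$. By the usual norm argument with pro-$\ell$ extensions, we may assume $k$ infinite. For $\lambda\in k$ and $\epsilon=0,1$ set
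\[ s=x^{-m},\qquad h_\epsilon=\lambda(1-x)+\frac\epsilon m(1+x+\dots+x^{m-1}). \]
Then $h_\epsilon(1)=\epsilon$, while $h_\epsilon(\zeta)=\lambda(1-\zeta)$ for the other $m$-th roots of unity $\zeta$. Given finitely many cycles, choose $\lambda$ so that the $h_\epsilon$ are non-constant and the values $\lambda(1-\zeta)$, $\zeta\neq1$, and $h_\epsilon(0)$ are ordinary. Define
\[ \Gamma Z=Z[h_1,s]-Z[h_0,s]+\square\times\partial^0_iZ, \]
where the last term is degenerate in $z_i$. By \eqref{4.2},
\[ \partial^0_iZ[h_\epsilon,s]=0,\qquad
\partial^1_iZ[h_\epsilon,s]=\partial^\epsilon_iZ+\sum_{\zeta\ne1}[\zeta]\,Z|_{\lambda(1-\zeta)}. \]
Hence $\Gamma$ satisfies \eqref{2.1} with $e=1$.

Let $Y$ be a component of a face of $Z$ in the other variables, and consider a place of a component $Y'$ of $Y[h_\epsilon,s]$. Both $h_\epsilon$ and $s$ are finite maps $\P^1\to\P^1$. So a component of $\widetilde Y$ over $Y'$ has a normal model which is finite over both $\widehat Y$ and $\widehat{Y'}$. Extend the place to a divisor $v$ on this model. It lies over a prime divisor $V$ of $\widehat Y$, and $v(tx)>0$. The $a_j$ with $j\ne i$ are the same for the new place as for $V$. There are three cases.

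\emph{Case $v(x)>0$.} On $V$ the old coordinate $z_i$ has the ordinary value $h_\epsilon(0)$. So $V\not\subset D_Y$, and $t$, $z_j$, $1-z_j$ are units along $V$. The new place has $b=0$, and its only non-zero $a_j$ is $a_i=mv(x)=mv(tx)$. It is generic.

\emph{Case $v(x)=0$.} Here $V$ is a place of $Y$, and $a_i=0$ both before and after. The new variable contributes $v(1-x^m)$ to $b$. We cannot have $x\equiv\zeta\ne1$, because $\lambda(1-\zeta)$ is ordinary. So
\[ v(1-x^m)=v(1-x)\le v(h_\epsilon(x)-\epsilon), \]
and $b$ does not increase. The new place satisfies each of our conditions which $V$ satisfies.

\emph{Case $v(x)<0$.} Again $V$ is a place of $Y$. At $V$ we have
\[ 0<a_i\le-(m-1)v(x)<mv(t). \]
So $V$ is not generic, and if it satisfies $(\msup)$ or $(\BE)$, it does so through an index $j\ne i$. At the new place $a_i=0$. The term $mv(t)$ has dropped by $m|v(x)|$, and $b$ has grown by $v(s)=m|v(x)|$. Thus $(\msup)$ and $(\BE)$ are preserved.

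The faces in the variable $z_i$ are covered by lemma \ref{lem:slice}, and $(\msum)$ by lemma \ref{lem:op}. We conclude that $\Gamma$ preserves each $\sZ_P$. Moreover, every non-generic place on a face of a component of $\Gamma Z$ has $a_i=0$ (or does not involve $z_i$). Its other $a_j$ are proportional to those of a non-generic place on a face of a component of $Z$.

Now represent a class in $H_n(\sZ_P/\sZ_\gen)$ as in lemma \ref{lem:homotopy}(i). Apply $\Gamma$ in the variables $z_1,\dots,z_n$ in turn, with a new $\lambda$ each time. By lemma \ref{lem:homotopy}(ii) the class does not change. At the end a non-generic place would have all $a_j=0$, contrary to $(\msum)$. So the resulting cycle lies in $\sZ_\gen$.
\end{proof}

\begin{remark}
For $m=2$ the correspondence above is a variant of the curve used in \cite{BE}, \S 6, to prove Cathelineau's relation. Example \ref{ex:two} shows that the hypothesis $1/m\in k$ cannot be removed from the theorem. Together with \cite{R}, the theorem gives \eqref{1.1} in every characteristic $\ne2$.
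\end{remark}

\begin{remark}\label{rem:ssup}
The strong sup condition of \cite{KP} asks for a single index $i$ with $mv(t)\le a_i$ at all places of $Z$. It was conjectured there to give the same groups as well. Take $X=\Spec k$ and $q=1$. If a surface in $\A^1\times\square^2$ satisfies this condition with $i=1$, then $1/t$ is integral over $\square\times\P^1$. Its minimal polynomial does not involve $z_2$, so the surface is degenerate. Hence the curve $1+t^{2m}z(1-z)=0$, which meets no proper face, has non-zero class in the strong sup theory. But it bounds the surface $1+t^{2m}z_1(1-z_1)z_2=0$, which satisfies $(\msup)$.
\end{remark}

\section{The additive Chow groups in characteristic $0$}

From now on $k$ has characteristic $0$. By theorem \ref{thm:compare} we may work with the sum condition. We fix $q\ge1$ and write $\sZ(m)$ for the complex $\sZ^q_\msum(k,\bullet)$ with modulus $m$. The first step is to show that the modulus of a class can be raised at will.

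The group ring of $\Q^\times$ acts through the operators $[c]$. Put $\Lambda=\Q[\Q^\times]$, let $\chi_j:\Lambda\to\Q$ be the character $[c]\mapsto c^{-j}$, and let $I_N=\bigcap_{0<j<N}\ker\chi_j$. To a non-zero $\sum n_c[c]\in I_N$ with integer coefficients we attach
\[ g=\prod(1-x/c)^{n_c}\equiv1\bmod x^N,\qquad s=1/(1-g). \]
For this $s$, formula \eqref{4.2} gives
\begin{equation}\label{5.1}
(\partial^1_i-\partial^0_i)\,Z[h,s]=\sum n_c[c]\,Z|_{h(c)} .
\end{equation}

The next lemma is a special case of the Witt vector module structure of \cite{R}, \cite{KP2}.

\begin{lem}\label{lem:weights}
$H_n(\sZ(m))$ is a $\Q$-vector space, and it is killed by $I_m$.
\end{lem}
\begin{proof}
Represent a class by a $Z$ with zero faces, and apply \eqref{5.1} to $\square\times Z$ with $h=0$. This shows that the integral elements of $I_m$ act as zero. For an integer $r\ge2$, one such element is $\prod_{0<j<m}([1/r]-r^j)$. It is congruent to a unit modulo $r$, so $r$ acts invertibly.
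\end{proof}

We therefore take cycles with rational coefficients.

\begin{prop}\label{prop:raise}
For $N\ge m$, the map $H_n(\sZ(N))\to H_n(\sZ(m))$ is surjective.
\end{prop}
\begin{proof}
Choose $e\in\Lambda$ with $\chi_j(e)=1$ for $0<j<m$ and $\chi_j(e)=0$ for $m\le j<N$. In the group ring $\Lambda[\tau^\Q]$, let $\sR$ be the $\Lambda$-module generated by the elements
\begin{equation}\label{5.2}
\sum n_c[c]\,\tau^{h(c)};\qquad n_c\in\Z,\quad \sum n_c[c]\in I_N,\quad h\in\Q[x],\quad\deg h<m .
\end{equation}
It is stable under affine substitutions in the exponents. We claim that $e(\tau-1)\in\sR$.

Constant $h$ give $\sR\supset I_N[\tau^\Q]$, so it suffices to show $\tau-1\in\chi_j(\sR)$ for $0<j<m$. Take $\sum n_c[c]=\prod_{0<l<N}(2^l[2]-1)$ and put
\[ \rho(\tau)=\sum n_c\,c^{-j}\tau^{c^j}\in\Q[\tau]. \]
Then $\rho(1)=0$ and $\rho'(1)=\sum n_c\ne0$. Taking $h=u+rx^j$ with $u\in\Z$, we see that $\chi_j(\sR)$ contains the ideal of $\Q[\tau^{\pm1}]$ generated by the $\rho(\tau^r)$, $r\ge1$. All powers of a common zero of these polynomials are zeros of $\rho$. So the common zeros are $r$-th roots of unity for some $r$, and they are simple zeros of $\rho(\tau^r)$. Hence $\tau^r-1$ lies in the ideal. Dividing the exponents by $r$ proves the claim.

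Fix an expression for $e(\tau-1)$ in terms of the elements \eqref{5.2}. Replacing each $h$ by $\lambda h$ gives an expression for $e(\tau^\lambda-1)$. Replacing each $h$ by $1+(\lambda-1)h$ gives one for $e(\tau^\lambda-\tau)$. For general $\lambda\in\Q$, their difference is an expression for $e(\tau-1)$ in which every exponent is $0$, $1$ or ordinary for a given finite set of cycles. Let $\Gamma_0Z$ be the corresponding $\Lambda$-linear combination of cycles $Z[h,s]$. By \eqref{5.1}, $(\partial^1_i-\partial^0_i)\Gamma_0=e(\partial^1_i-\partial^0_i)$. So
\[ \Gamma Z=\Gamma_0Z+\square\times(e\,\partial^0_iZ-\partial^0_i\Gamma_0Z) \]
satisfies \eqref{2.1}.

By lemma \ref{lem:op}, $\Gamma$ replaces $\delta_i$ by $1/N$ and keeps the other $\delta_j$. Applying it in each variable in turn, we see from lemma \ref{lem:homotopy} that $e^n$ kills $H_n(\sZ(m)/\sZ(N))$. But $e$ is the identity on $H_n(\sZ(m))$.
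\end{proof}

The second step uses motivic cohomology of singular schemes. For $Y$ of finite type over $k$, write $H^i(Y)$ for the motivic cohomology of Elmanto and Morrow with coefficients in $\Q(q)$, and $\bar H^i(Y)$ for its cdh-local version. We need the following facts (\cite{EM}, in particular Theorems 1.1 and 4.10; the $K$-theoretic form of (c) is due to \cite{CHW}).

\begin{itemize}
\item[(a)] $H^{2q}(Y)$ is a direct summand of $K_0(Y)\otimes\Q$, functorially in $Y$.
\item[(b)] $\bar H$ is homotopy invariant and has Mayer--Vietoris sequences for closed covers. On smooth $Y$ both theories are rational higher Chow groups. In particular, if $W\subset Y$ is closed of codimension $\ge q$, then $\bar H^{2q}_W(Y)$ is the space of codimension $q$ cycles supported on $W$, and $\bar H^i_W(Y)=0$ for $i\ne2q$.
\item[(c)] Let $\sC$ be the cone of $L\Omega^{<q}\to R\Gamma_{\rm cdh}(-,\Omega^{<q})$, with forms taken over $\Q$. There is a functorial exact sequence
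\[ H^{2q}(Y)\to\bar H^{2q}(Y)\to\H^{2q-1}(Y,\sC). \]
On smooth schemes the cdh and Zariski cohomology of each $\Omega^r$ agree.
\end{itemize}

The use of a double and of Grassmannians in the following proof is modeled on Levine's comparison of higher Chow groups with $K$-theory \cite{L1}.

\begin{prop}\label{prop:vanish}
$H_n(\sZ(m))=0$ for $n\ge q$.
\end{prop}
\begin{proof}
Let
\[ A=\Spec k[t,w_1,\dots,w_{n+1}];\qquad w_i=t^mz_i . \]
The open set $t\ne0$ is $\G_m\times\square^{n+1}$. The closures of its faces, which we again call faces, are affine spaces through the origin $o$. Let $\Sigma$ be the union of the facets $w_i=0$ and $w_i=t^m$. Let $T$ be the affine scheme obtained by gluing two copies of $A$ along $\Sigma$. These schemes are graded by $\deg t=1$, $\deg w_i=m$, and $\Lambda$ acts on forms of weight $j$ through $\chi_j$.

By proposition \ref{prop:raise} and lemma \ref{lem:homotopy}(i), a given class is represented by a cycle $Z$ with zero faces and modulus $N>mn$. Place $Z$ on the facet $w_{n+1}=t^m$. Its closure misses $t=0$. Indeed, a valuation centered there would have $a_i\le mv(t)$ for all $i$, contrary to $Nv(t)\le\sum a_i$.

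Consider the closed sets $W=\Sigma\cap\{f_1=\dots=f_q=0\}$, with $f_1\equiv1\bmod t$, which have codimension $\ge q$ in every face. By prime avoidance they form a directed system, stable under $\Q^\times$, and one of them contains the support of $Z$. Opposite facets meet only in $t=0$. So by (b), $\bar H^{2q}_W(\Sigma)$ is the space of compatible families of cycles on the facets with support in $W$. Let $\zeta$ be the family which is $Z$ on our facet and $0$ on the others.

The retraction of $T-W$ onto the second copy of $A-W$ makes $\bar H^{2q}(A-W,\Sigma-W)$ a direct summand of $\bar H^{2q}(T-W)$. Define $\beta$ to be the composition
\begin{multline}\label{5.3}
\bar H^{2q}(T-W)\to\bar H^{2q}(A-W,\Sigma-W)\\
\cong\bar H^{2q}(A,\Sigma-W)\to\bar H^{2q}_W(\Sigma).
\end{multline}
The isomorphism holds because $W$ has codimension $>q$ in $A$. The grading contracts both $A$ and $\Sigma$ to $o$, so $\bar H^*(A,\Sigma)=0$ and $\beta$ is onto. Choose $\eta$ with $\beta(\eta)=\zeta$. We want to lift $\eta$ to $H^{2q}(T-W)$.

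By Mayer--Vietoris, the cdh cohomology of $\Omega^r$ on open subsets of $T$ is computed by the complex
\begin{equation}\label{5.4}
\Omega^r_A\oplus\Omega^r_A\to\bigoplus_F\Omega^r_F\to\bigoplus_{F<F'}\Omega^r_{(F\cap F')_{\rm red}}\to\cdots,
\end{equation}
where $F,F'$ run through the facets. Over $t\ne0$ the divisor $\Sigma$ has simple normal crossings, so \eqref{5.4} is exact there in positive degrees. The cone of the map from $L\Omega^r_T$ to \eqref{5.4} thus has quasi-coherent cohomology, supported on $\Sigma$, and lying in degrees $\le0$ over $t\ne0$. Since $W$ is cut out of $\Sigma$ by $q$ equations, the cohomology of this cone with supports in $W$ vanishes in degrees $>q$. Only $r<q$ occurs in $\sC$, so $\H^{2q}_W(T,\sC)=0$. As $T$ is affine, we get a surjection
\begin{equation}\label{5.5}
\H^{2q-1}_{\rm cdh}(T,\Omega^{<q})=\H^{2q-1}(T,\sC)\twoheadrightarrow\H^{2q-1}(T-W,\sC).
\end{equation}

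We compute the left side in a weight $j$ with $0<j<m$. A form of such a weight does not involve the $w_i$. An intersection involving two opposite facets contributes $0$ to \eqref{5.4}, and every other term contributes $(\Omega^r_{k[t]})_j$. These terms are indexed by the cells of the sphere formed by two $(n+1)$-cubes with common boundary. So \eqref{5.4} has cohomology $(\Omega^r_{k[t]})_j$ in degrees $0$ and $n+1$, and none elsewhere. The complex $(\Omega^\bullet_{k[t]})_j$ is exact, so its truncation $(\Omega^{<q}_{k[t]})_j$ has cohomology only in degree $q-1$. The weight $j$ part of $\H^*_{\rm cdh}(T,\Omega^{<q})$ therefore lies in degrees $q-1$ and $q+n$. Neither equals $2q-1$.

By \eqref{5.5}, the obstruction to lifting $\eta$ is the image of a finite sum of classes with weights outside the range $0<j<m$. Choose $u\in\Lambda$ such that $\chi_j(u)=0$ for these weights and $\chi_j(u)=1$ for $0<j<m$. In the limit over $W$ all our maps are $\Lambda$-linear. Replace $Z$ by $uZ$, which has the same class by lemma \ref{lem:weights}, and enlarge $W$. By (c) we may then assume that $\eta$ comes from $H^{2q}(T-W)$.

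The scheme $T-W$ is quasi-affine, so its vector bundles are globally generated. By (a), $\eta=\phi^*\gamma$, where $\phi$ maps $T-W$ to a product of Grassmannians and $\gamma$ is a cycle of codimension $q$. Replace $\gamma$ by a general translate. By Kleiman's theorem, $\phi^{-1}|\gamma|$ then has codimension $\ge q$ in both copies of $A-W$ and in every face, and it misses $o$. Let $C_1,C_2$ be the pullbacks of $\gamma$ to the two copies, and let $C$ be the closure of $C_1-C_2$ in $A$.

Let $S\subset A$ be the union of $W$ and the image of $\phi^{-1}|\gamma|$. It is closed, has codimension $\ge q$ in every face, and misses $o$. Carry out \eqref{5.3} with supports in $S$. This gives a class in $\bar H^{2q}_S(A,\Sigma-W)$ whose images in $\bar H^{2q}_S(A)$ and $\bar H^{2q}_W(\Sigma)$ are $C$ and $\zeta$. So $C$ and $\zeta$ have the same restriction to $\bar H^{2q}_S(F)$ for each facet $F$. In other words, one face of $C$ is $Z$ and the others are zero.

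Finally, a valuation with $mv(t)>\sum a_i$ has $v(t)>0$ and $v(w_i)>0$ for all $i$, so it is centered at $o$. As $S$ misses $o$, the restriction of $C$ to $t\ne0$ is closed in $\A^1\times\square^{n+1}$ and satisfies $(\msum)$. Hence $Z$ is a boundary.
\end{proof}

\begin{thm}\label{thm:all}
Let $k$ be a field of characteristic $0$, and let $m\ge2$, $q\ge1$. Then
\[ TH^q_M(k,q;m)\cong(\Omega^{q-1}_k)^{\oplus(m-1)};\qquad TH^i_M(k,q;m)=0\ \text{ for } i\ne q. \]
The same holds for the other three modulus conditions.
\end{thm}
\begin{proof}
By theorem \ref{thm:compare} the four conditions give the same groups. For $i>q$ there are no cycles. The case $i<q$ is proposition \ref{prop:vanish}. For $i=q$ the group is $\mathbb W_{m-1}\Omega^{q-1}_k\cong(\Omega^{q-1}_k)^{\oplus(m-1)}$ by \cite{R}.
\end{proof}

\begin{remark}\label{rem:park}
Take $m=2$. On a curve in $\A^1\times\square^2$ with $2v(t)\le a_1$ at all places, the regulator of \cite{P1} is
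\[ R=\sum_{t=0}\operatorname{res}\ \frac{1-y_1}{t^3}\,\frac{dy_2}{y_2}. \]
Consider the surface $S\subset\A^1\times\square^3$ parametrized by
\[ (t,y_1,y_2,y_3)=\Big(xu,\ \frac{(1-x)^2}{1-2x},\ 1-u^2,\ 2+u\Big). \]
Here $\widehat S=\P^1_x\times\P^1_u$. The places are $x=0$ and $u=0$, and both are generic. The faces are the curves $x=1$ (twice), $x=1/2$, $u=1$ and $u=-2$. Each has one place, which is generic. So $S$ is admissible for all four conditions. On the last two curves the second cube coordinate is constant, and $R=0$. On the curve $x=c$ one finds $R=1/(2c^3)$. Thus
\[ R(\partial S)=\pm(2-8)/2\ne0 . \]
The proof in \cite{P1} passes to a resolution of the surface and assumes that $(\msup)$ persists there (Definition 2.4(3) of the arXiv version). This fails on the exceptional divisor over $x=u=0$, where $v(t)=a_1=a_2=2$ and $a_3=0$. The strong sup condition does persist, so the objection does not apply to it. A related difference between modulus conditions was observed by \"Unver \cite{U}.
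\end{remark}

\section{Additive polylogarithm cycles}

We keep $k$ of characteristic $0$. Let $\widetilde\sN=\sN\oplus T\sN$ be the differential graded algebra of alternating cycles in \cite{BE}, \S 4, where $\sN$ is the algebra of \cite{BK}. Let $\widetilde\sM=\sM\oplus T\sM$ be its co-Lie algebra. Fix $a\in k-\{0,1\}$. The polylogarithm cycles $\{a\}_n\in\sN(n)^1$ satisfy
\[ \partial\{a\}_n=\{a\}_{n-1}\cdot\{1-a\}_1, \]
where $\{a\}_1$ is the point $y=1-a$. Let $\langle a\rangle_1$ be the point $t=1/a$. Its class in $TH^1_M(k,1)=k$ is $a$.

Let $T\sN_\gen$ consist of the alternating cycles in $\sZ_\gen\otimes\Q$ for $m=2$. Summing over branches shows that these satisfy \cite{BE}, Definition 4.1, whether or not one normalizes. So $T\sN_\gen\subset T\sN$. It is an $\sN$-submodule, since the places of an external product $Z\times Y$ are the components of $V\times Y$, for $V$ a place of $Z$. The alternating projection makes its cohomology a direct summand of the groups in theorem \ref{thm:all}.

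\begin{thm}\label{thm:polylog}
For $n\ge2$ there are cycles $\langle a\rangle_n\in T\sN_\gen(n)^1$, of codimension $n$ on $\A^1\times\square^{2n-2}$, with
\[ \partial\langle a\rangle_n=\langle a\rangle_{n-1}\cdot\{1-a\}_1+\langle1-a\rangle_1\cdot\{a\}_{n-1}. \]
Each is determined up to a boundary by the preceding one. They define elements of $T\sM(n)$ whose cobracket is given by the same formula.
\end{thm}
\begin{proof}
We argue by induction. Call the right side $R_n\in T\sN_\gen(n)^2$. The class of $R_2$ in $TH^2_M(k,2)=\Omega^1_k$ is $da+d(1-a)=0$. For $n\ge3$ the Leibniz rule gives, as in \cite{BE},
\[ \partial R_n=R_{n-1}\cdot\{1-a\}_1-\langle1-a\rangle_1\cdot\{a\}_{n-2}\cdot\{1-a\}_1=0, \]
because $\{1-a\}_1$ has square zero. By theorem \ref{thm:all}, $TH^2_M(k,n)=0$ for $n\ge3$. So in all cases $R_n$ is a boundary. Uniqueness follows from $TH^1_M(k,n)=0$.

Let $\mathfrak p$ be the co-Lie algebra with basis the symbols $\langle a\rangle_n$, $\{a\}_n$, $\langle1-a\rangle_1$, $\{1-a\}_1$ and the above cobrackets. Our cycles define a map of differential graded algebras $\bigwedge^\bullet\mathfrak p\to\widetilde\sN$. Taking indecomposables in $H^0$ of the bar construction gives a map of co-Lie algebras $\mathfrak p\to\widetilde\sM$. This proves the last assertion.
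\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} F. Binda, S. Saito, \emph{Relative cycles with moduli and regulator maps}, J. Inst. Math. Jussieu 18 (2019).

\bibitem{BE} S. Bloch, H. Esnault, \emph{The additive dilogarithm}, Doc. Math., Extra Volume Kato (2003), 131--155.

\bibitem{BK} S. Bloch, I. Kriz, \emph{Mixed Tate motives}, Ann. of Math. 140 (1994).

\bibitem{CHW} G. Corti\~nas, C. Haesemeyer, C. Weibel, \emph{$K$-regularity, cdh-fibrant Hochschild homology, and a conjecture of Vorst}, J. Amer. Math. Soc. 21 (2008).

\bibitem{EM} E. Elmanto, M. Morrow, \emph{Motivic cohomology of equicharacteristic schemes}, arXiv:2309.08463.

\bibitem{GK} R. Gupta, A. Krishna, \emph{Relative $K$-theory via $0$-cycles in finite characteristic}, Ann. K-Theory 6 (2021).

\bibitem{KS} K. Kato, S. Saito, \emph{Global class field theory of arithmetic schemes}, Contemp. Math. 55 (1986).

\bibitem{Ke} M. Kerz, \emph{Milnor $K$-theory of local rings with finite residue fields}, J. Algebraic Geom. 19 (2010).

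\bibitem{KL} A. Krishna, M. Levine, \emph{Additive higher Chow groups of schemes}, J. Reine Angew. Math. 619 (2008).

\bibitem{KP} A. Krishna, J. Park, \emph{Moving lemma for additive higher Chow groups}, Algebra Number Theory 6 (2012), 293--326; arXiv:0909.3155.

\bibitem{KP2} A. Krishna, J. Park, \emph{On additive higher Chow groups of affine schemes}, Doc. Math. 21 (2016).

\bibitem{L1} M. Levine, \emph{Bloch's higher Chow groups revisited}, Ast\'erisque 226 (1994), 235--320.

\bibitem{L2} M. Levine, \emph{Smooth motives}, in Motives and algebraic cycles, Fields Inst. Commun. 56 (2009).

\bibitem{NS} Yu. Nesterenko, A. Suslin, \emph{Homology of the general linear group over a local ring, and Milnor's $K$-theory}, Math. USSR Izv. 34 (1990).

\bibitem{P1} J. Park, \emph{Regulators on additive higher Chow groups}, Amer. J. Math. 131 (2009); arXiv:math/0605702.

\bibitem{P2} J. Park, \emph{Algebraic cycles and additive dilogarithm}, Int. Math. Res. Not. (2007); arXiv:math/0607220.

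\bibitem{P3} J. Park, \emph{The big de Rham--Witt forms over fields and motives of non-reduced schemes}, arXiv:2512.01254.

\bibitem{R} K. R\"ulling, \emph{The generalized de Rham--Witt complex over a field is a complex of zero-cycles}, J. Algebraic Geom. 16 (2007), 109--169.

\bibitem{RS} K. R\"ulling, S. Saito, \emph{Higher Chow groups with modulus and relative Milnor $K$-theory}, Trans. Amer. Math. Soc. 370 (2018).

\bibitem{T} B. Totaro, \emph{Milnor $K$-theory is the simplest part of algebraic $K$-theory}, K-Theory 6 (1992), 177--189.

\bibitem{U} S. \"Unver, \emph{Infinitesimal Chow dilogarithm}, arXiv:1712.07341.

\end{thebibliography}

\end{document}
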